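\documentclass[a4paper, 11pt]{article}

\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{indentfirst}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}{Lemma}[section]
\newtheorem{Prop}{Proposition}[section]
\newtheorem{cor}{Corollary}[section]
\theoremstyle{remark}
\newtheorem{es}{Example}[section]
\newtheorem{oss}{Remark}[section]

\newcommand{\be}{\begin{equation}}
\newcommand{\ee}{\end{equation}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\CP}{\mathbb{C}\mathbb{P}}
\newcommand{\Mc}{\mathcal{M}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\p}{\partial}
\newcommand{\eps}{\varepsilon}
\newcommand{\nz}{\nabla_{z}}
\newcommand{\nzb}{\nabla_{\bar z}}
\newcommand{\av}[2]{\mathbf{m}_{#1}\!\left[#2\right]}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

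\begin{document}

\title{\textbf{The second main theorem for\\ pseudo holomorphic curves}}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\textbf{Abstract}: \textit{We prove Cartan's second main theorem, with multiplicities truncated at level two, for entire curves and lines in $\CP^2$ endowed with an arbitrary tame almost complex structure. No growth condition is imposed on the curve, and the resulting defect relation is sharp for every such structure. For tame structures on closed symplectic manifolds of any dimension we prove the second main theorem of Eremenko and Sodin and deduce Green's hyperbolicity theorem. The role of plurisubharmonic potentials is taken over by a mass estimate for proper transforms under an algebraic blow up.}

\section{Introduction}
\label{intro}

A non-constant holomorphic map defined on the whole plane cannot avoid too many targets. Picard's theorem is the first instance of this principle. Nevanlinna's theory makes it quantitative, by comparing the area covered by a large disk with the number of times that the disk meets each target. The \textit{first main theorem} bounds each of these numbers from above by the area. The \textit{second main theorem}, which lies deeper, bounds their sum from below.

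\medskip

For holomorphic curves and hyperplanes in $\CP^n$ the second main theorem is due to H. Cartan \cite{C}, and L. Ahlfors gave a geometric proof in \cite{A2}. It implies that the defects of a linearly non-degenerate curve add up to at most $n+1$. For hypersurfaces of any degree, A. Eremenko and M. Sodin \cite{ES} obtained the bound $2n$ by potential theory, and M. Ru \cite{Ru} obtained $n+1$ for algebraically non-degenerate curves. A qualitative counterpart is M. Green's theorem \cite{Gre} that the complement of $2n+1$ hyperplanes in general position is hyperbolically embedded.

M. Gromov \cite{Gro} discovered that the incidence geometry of the projective plane does not depend on integrability: every tame almost complex structure $J$ on $\CP^2$ has its own lines and conics. The Pl\"ucker formulae for closed curves survive as well (J.-C. Sikorav \cite{Sik}). One is led to ask whether the same is true of value distribution theory.

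Theorems of Picard type are known. R. Debalme and S. Ivashkovich \cite{DI} studied the complement of five $J$-lines in general position, and J. Duval \cite{Du} proved that it is always hyperbolic. B. Saleur \cite{Sa} extended the theorems of Borel and Bloch on the complement of four lines. These results concern curves that omit the lines altogether. Recently D. T. Huynh and Y. Chen \cite{HC}, extending work of B. Da Costa and J. Duval \cite{DD}, obtained a quantitative result for \textit{Brody curves}, that is, for curves with bounded derivative. To our knowledge Cartan's theorem itself has remained open for non-integrable $J$, and so has Green's theorem above real dimension four. We prove both.

\medskip

\textbf{Setting}. Throughout, $(\Mc, \om)$ is a closed symplectic manifold and $J$ is a smooth almost complex structure \textit{tamed} by $\om$. This means that $|v|^2:=\om(v,Jv)$ is positive for $v \neq 0$, and we use this as our Hermitian metric. An \textbf{entire curve} is a non-constant smooth map $f:\C \to \Mc$ with $\p_y f = J \p_x f$. We write $z=x+iy$ and $f':=\p_x f$, so that $f^*\om=|f'|^2 dx\wedge dy$.

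Let $B_t=\{|z|<t\}$. For a measure $\mu$ on $\C$ (or a function, or a two-form, regarded as a measure) set
\[ I(r,\mu):=\int_1^r \mu(B_t)\,\frac{dt}{t}. \]
The \textbf{characteristic} of $f$ is $T(r):=I(r,f^*\om)$. It tends to infinity with $r$.

A \textbf{$J$-hypersurface} is a closed embedded submanifold $D$ of real codimension two with $J$-invariant tangent spaces. If $f(\C)\not\subset D$, then $f^{-1}(D)$ is discrete and each of its points has a positive intersection multiplicity $k(z,D)$. We put $k(z,D)=0$ elsewhere. The counting function and its truncation are
\[ N(r,D):=I\Big(r,\sum_z k(z,D)\,\delta_z\Big), \qquad N^{[2]}(r,D):=I\Big(r,\sum_z \min\{k(z,D),2\}\,\delta_z\Big). \]
A statement holds \textbf{for most $r$} if it holds outside a set $X\subset[1,\infty)$ with $\int_X dr/r<\infty$. We denote by $S(r)$ any quantity that is $O\big(\sqrt{T(r)\log T(r)}\big)$ for most $r$.

On $\CP^2$ we take for $\om$ the Fubini-Study form, normalized to give area $1$ to a line. A \textbf{$J$-line} is a $J$-holomorphic sphere of area $1$. These spheres are embedded, and two distinct ones meet transversally at a single point (see the appendix). Distinct $J$-lines are in \textit{general position} if no three are concurrent.

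\medskip

The classical theory starts from the fact that the logarithm of a defining function of $D$ is plurisubharmonic up to a bounded curvature term. This is false for general $J$.

\begin{es}
\label{es:nopotential}
Give $\C^2$ the structure whose $(1,0)$-forms are spanned by $dz$ and $dw-\bar w\,d\bar z$. A graph $w=w(z)$ is pseudo holomorphic when $w_{\bar z}=\bar w$, so $\{w=0\}$ is such a graph. Along any other one
\[ \Delta \log|w| = 4-4\re\big(\bar w\, w_z/w^2\big) \quad \text{where } w\neq 0. \]
Real linear combinations of the solutions $c\exp(2\re(c^2z))$, with $c=1, e^{\pm i\pi/4}$, give a bounded family with $w(0)=\delta>0$ and $w_z(0)=1$. The Laplacian at the origin is then $4-4/\delta$, which has no lower bound as $\delta\to0$.
\end{es}

Our main result is that Cartan's inequality holds nevertheless.

\begin{thm}
\label{thm:main1}
Let $J$ be any almost complex structure on $\CP^2$ tamed by $\om$, and let $L_1,\dots,L_q$ be $J$-lines in general position. Let $f$ be an entire curve whose image is not contained in a $J$-line. Then, for most $r$,
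\[ (q-3)\,T(r)\leq \sum_{j=1}^q N^{[2]}(r,L_j)+O\Big(\sqrt{T(r)\log T(r)}\Big). \]
\end{thm}

A more general form, valid for any arrangement of lines, is given in theorem \ref{thm:main3}.

Define the \textit{defect} $\delta(L)$ as the supremum of the numbers $\delta$ such that $N^{[2]}(r,L)\leq(1-\delta)T(r)$ for most $r$. We obtain the \textbf{defect relation} $\sum_j\delta(L_j)\leq3$. In particular an entire curve that omits four lines in general position lies in a $J$-line, which is the Borel theorem of \cite{Sa}. Using also proposition \ref{Prop:fmt} below, if all the intersections of $f$ with $L_j$ have multiplicity at least $k_j$, then $\sum_j(1-2/k_j)\leq 3$.

The constant $3$ is attained for \underline{every} tame $J$. Take a smooth $J$-conic (see \cite{Gro}), remove two points and cover what is left by the exponential map. This curve omits the tangent lines at the two points and the line that joins them.

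\medskip

In higher dimensions the literal analogue of Cartan's theorem is false (remark \ref{oss:dimsix}). The inequality of Eremenko and Sodin, on the other hand, persists.

\begin{thm}
\label{thm:main2}
Let $J$ be a tame almost complex structure on a closed symplectic manifold $(\Mc,\om)$. Let $D_1,\dots,D_q$ be $J$-hypersurfaces, with $D_j$ Poincar\'e dual to $d_j[\om]$, $d_j>0$. Let $f$ be an entire curve contained in none of them, and assume that no point of $\overline{f(\C)}$ lies on more than $m$ of the $D_j$. Then, for most $r$,
\[ (q-2m)\,T(r)\leq\sum_{j=1}^q\frac{N(r,D_j)}{d_j}+o(T(r)). \]
\end{thm}

\begin{cor}
\label{cor:green}
Let $\Mc$, $J$ and $D_1,\dots,D_q$ be as in theorem \ref{thm:main2}. Assume that no point of $\Mc$ lies on more than $m$ of the $D_j$ and that $q\geq 2m+1$. Then $\Mc\setminus\bigcup_j D_j$ is hyperbolically embedded: there is a constant $C$ such that $|u'(0)|\leq C$ for every $J$-holomorphic map $u:B_1\to\Mc\setminus\bigcup_jD_j$.
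\end{cor}

For hypersurfaces in general position in real dimension $2n$ one takes $m=n$. The case of five lines in $\CP^2$ is Duval's theorem. We do not know whether the constant $3$ of theorem \ref{thm:main1} extends to plane $J$-curves of higher degree, as it does in \cite{Ru} for the standard structure. For embedded curves theorem \ref{thm:main2} gives $4$.

\medskip

\textbf{Sketch of the proof}. Our starting point is C. Bellettini's work \cite{B} on tangent cones to positive currents, where potentials are missing for the same reason as here. He performs an algebraic blow up in coordinates adapted to $J$. He then bounds the mass of the proper transform by combining positivity with an integration by parts against a singular primitive of the Fubini-Study form. We transplant this mechanism from small balls around a point to large disks in an entire curve.

\medskip

\textit{The blow up}. The centre will be the zero section of a vector bundle $E\to\Mc$, and the object to be transformed a section $\si$ of $E$ along $f$. Adaptation to $J$ takes the form $|\nzb\si|\leq C|f'||\si|$, which keeps the effect of non-integrability bounded after blowing up. The singular primitive is the angular form $\alpha$ of $\si$. Its differential is bounded from below, unlike the Laplacian in example \ref{es:nopotential}, and it controls the mass of the proper transform. The form $\alpha$ differs from the conjugate differential of $\log|\si|$ by $O(|f'|)$. After integration this costs only the \textit{length} of the boundary, which is negligible compared with the area. We obtain a Jensen formula and a lemma on the logarithmic derivative.

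\medskip

\textit{The Wronskian}. In $\CP^2$ we measure the deviation of $f$ from its tangent $J$-line by a section $W$ of $\Lambda^2_{\C}T\CP^2$. It vanishes identically on lines, and this forces it to satisfy the differential inequality above. Jensen's formula for $W$ produces the term $3T(r)$. Finally, $W$ is bounded by the product of the distances to any two of the given lines, up to logarithmic derivatives.

\medskip

Several ingredients have classical models. The length-area method is due to Ahlfors \cite{A1}, and its integrated form to J. Miles \cite{Mi}. Wronskians built from connections were used by Y.-T. Siu \cite{Siu}, and the geometric view of logarithmic derivatives is that of M. McQuillan \cite{McQ}. Once Jensen's formula is available, our proof of theorem \ref{thm:main2} follows the scheme of \cite{ES} and \cite{E}. In a related spirit, Z. Zhang \cite{Z} has bounded the genus of closed pseudo holomorphic curves by studying the displacement between two of their points.

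Section \ref{growth} contains the growth estimates and the statement of theorem \ref{thm:main3}. In section \ref{tools} we construct the sections, which are blown up in section \ref{blowup}. The theorems are proved in section \ref{proof}, with the help of two lemmas from the appendix.

\section{Growth of entire curves}
\label{growth}

We write $\av{r}{h}$ for the mean of a function $h$ on the circle $|z|=r$. Constants may depend on $f$ unless we say otherwise. The length term mentioned above is
\[ \Lc(r):=\int_1^r\av{t}{|f'|}\,dt . \]

\begin{lem}
\label{lem:growth}
Let $h\geq0$ be locally integrable on $\C$. For most $r$ we have
\[ \av{r}{h}\leq(2+I(r,h))^4,\qquad \av{r}{\log^+|f'|}=O(\log T(r)),\qquad \Lc(r)=S(r). \]
\end{lem}

\begin{proof}[\textbf{proof of lemma \ref{lem:growth}}]
A non-decreasing function $F\geq1$ of the variable $\log r$ satisfies $F'\leq F^2$ outside a set of finite measure, because $\int F'/F^2\leq1$. Applying this to $1+I(r,h)$ and to $1+\int_{B_r}h$ we get, for most $r$,
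\[ \int_{B_r}h\leq(1+I(r,h))^2, \qquad 2\pi r^2\,\av{r}{h}\leq\Big(1+\int_{B_r}h\Big)^2. \]
This gives the first claim. The second follows by taking $h=|f'|^2$ and using the concavity of the logarithm.

Let $A(t)=\int_{B_t}|f'|^2$. The zeros of $f'$ are isolated, so $A(1)>0$. Since $A'(t)\geq t\,\av{t}{|f'|}^2$, the Cauchy-Schwarz inequality gives
\[ \Lc(r)^2\leq\int_1^r\frac{A'}{A}\,dt\,\int_1^rA\,\frac{dt}{t}=T(r)\log\frac{A(r)}{A(1)}. \]
We have just seen that $A(r)\leq(1+T(r))^2$ for most $r$.
\end{proof}

For a $J$-hypersurface $D$ set $\lambda_D(z):=-\log\dist(f(z),D)$. The first main theorem, proved in section \ref{blowup}, reads as follows.

\begin{Prop}
\label{Prop:fmt}
If $D$ is Poincar\'e dual to $d\,[\om]$ and $f(\C)\not\subset D$, then
\[ \av{r}{\lambda_D}+N(r,D)=d\;T(r)+S(r). \]
\end{Prop}

So a lower bound for the counting functions amounts to an upper bound for the means of the $\lambda_D$. We prove it in the form that P. Vojta \cite{V} gave to Cartan's theorem.

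\begin{thm}
\label{thm:main3}
Let $J$ be a tame almost complex structure on $\CP^2$ and let $L_1,\dots,L_q$, $q\geq2$, be \underline{any} distinct $J$-lines. Let $f$ be an entire curve not contained in a $J$-line, and set
\[ e(z):=\max_{i\neq j}\big\{(k(z,L_i)-2)^++(k(z,L_j)-2)^+\big\}. \]
Then
\[ \av{r}{\max_{i\neq j}\big(\lambda_{L_i}+\lambda_{L_j}\big)}+I\Big(r,\sum_ze(z)\,\delta_z\Big)\leq3\,T(r)+S(r). \]
\end{thm}

\begin{oss}
\label{oss:implies}
This implies theorem \ref{thm:main1}. For lines in general position we have $\sum_j\lambda_{L_j}\leq\max_{i\neq j}(\lambda_{L_i}+\lambda_{L_j})+C$, and the second term on the left equals $\sum_j\big(N(r,L_j)-N^{[2]}(r,L_j)\big)$. It remains to apply proposition \ref{Prop:fmt} to each line.
\end{oss}

\begin{oss}
Given distinct points $P_1,\dots,P_q$, choose two lines through each of them. We obtain the analogue of Ahlfors' defect relation for points \cite{A2}:
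\[ \sum_j\av{r}{-\log\dist(f,P_j)}\leq\tfrac32\,T(r)+S(r). \]
\end{oss}

\section{Sections adapted to $J$}
\label{tools}

Let $E\to\Mc$ be a Hermitian vector bundle with a unitary connection. On sections of $f^*E$ we set $\nz=\frac12(\nabla_x-i\nabla_y)$ and $\nzb=\frac12(\nabla_x+i\nabla_y)$. We call a $C^1$ section $\si\not\equiv0$ of $f^*E$ \textbf{adapted} if it is smooth where it does not vanish and, for some constant $C$,
\be
\label{eq:adapted}
|\nzb\si|\leq C\,|f'|\,|\si| \quad\text{on } \C.
\ee
The notion does not depend on the connection chosen on $E$.

In a local frame an adapted section solves a linear equation $\p_{\bar z}\si+A\si=0$ with $A$ bounded. By the similarity principle (\cite{MS}, section 2.3), such a solution is locally the product of an invertible matrix of class $W^{1,4}$ and a holomorphic vector. So the zeros of $\si$ are isolated, and near a zero $z_0$
\be
\label{eq:similarity}
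\si=(z-z_0)^k\,\tau,\qquad k\geq1,\quad\tau\in W^{1,4}\subset C^0,\quad\tau(z_0)\neq0.
\ee
Let $\nu_\si$ be the measure with mass $k$ at each such zero. If $\si$ is smooth at $z_0$, then (\ref{eq:similarity}) and Taylor's formula give
\be
\label{eq:simplepole}
|\nabla\si|/|\si|=O\big(|z-z_0|^{-1}\big).
\ee

\medskip

\textbf{The derivative}. We regard $T\Mc$ as a complex vector bundle and use its canonical connection, the unitary connection whose torsion has no $(1,1)$-part (see \cite{Ga}). The torsion vanishes on the pair $(f',Jf')$, hence $\nabla_yf'=\nabla_x(Jf')=J\nabla_xf'$. In other words
\be
\label{eq:derivative}
\nzb f'=0,
\ee
and $f'$ is adapted. We write $f'':=\nz f'=\nabla_xf'$.

\medskip

\textbf{Defining sections}. Let $D$ be a $J$-hypersurface. Its normal bundle is a complex line bundle. Pull it back to a tubular neighbourhood and use the tautological section to glue it to the trivial bundle on $\Mc\setminus D$. We get a line bundle $E_D$, with first Chern class dual to $D$, and a section $s$ that vanishes exactly on $D$, transversally and with complex linear derivative. Fix a metric with $|s|\leq1$ and a unitary connection. Then $|s|$ is comparable to the distance from $D$.

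Split $\nabla s=\p s+\bar\p s$ into its complex linear and antilinear parts. The second vanishes on $D$. By Hadamard's lemma and a partition of unity,
\be
\label{eq:B}
\bar\p s(v)=b(v,s)
\ee
for a smooth tensor $b$ on $\Mc$, antilinear in the first argument and real linear in the second.

\begin{lem}[\textbf{the defining section and its first jet are adapted}]
\label{lem:jet}
If $f(\C)\not\subset D$, then the smooth sections $s_f:=s\circ f$ of $f^*E_D$ and
\[ \si_D:=\big(s_f\otimes f',\ \nz s_f\big) \quad\text{of } f^*\big((E_D\otimes T\Mc)\oplus E_D\big) \]
are adapted.
\end{lem}

\begin{proof}[\textbf{proof of lemma \ref{lem:jet}}]
We have $\nz s_f=\p s(f')$ and $\nzb s_f=b(f',s_f)$. So $s_f$ is adapted and $|\nabla s_f|\leq C|\si_D|$. By (\ref{eq:derivative}), $|\nzb(s_f\otimes f')|\leq C|f'|^2|s_f|$.

For the second component, commuting the derivatives gives
\[ \nzb\nz s_f=\nz\big(b(f',s_f)\big)+O\big(|f'|^2|s_f|\big). \]
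The terms in which the derivative falls on $b$ or on $s_f$ are $O(|f'||\si_D|)$. Since $b$ is antilinear in its first argument, the remaining ones add up to
\[ \tfrac12\big(b(\nabla_xf',s_f)-i\,b(\nabla_yf',s_f)\big)=b(\nzb f',s_f)=0. \qedhere \]
\end{proof}

The order of $s_f$ at $z$ is the multiplicity $k(z,D)$. The order of $\si_D$ there is at least $(k(z,D)-1)^+$.

\medskip

\textbf{The Wronskian}. For the rest of this section $\Mc=\CP^2$. By lemma \ref{lem:A1}, each vector $v\neq0$ is tangent to a unique $J$-line. Let $\gamma$ be a local $J$-holomorphic parametrization of this line with $\gamma'(0)=v$, and set
\[ \Gamma(v):=\gamma'(0)\wedge\gamma''(0)\in\Lambda^2_{\C}T\Mc . \]
Under a holomorphic change of parameter $\phi$ we have
\be
\label{eq:reparam}
(\gamma\circ\phi)'=\phi'\,\gamma',\qquad(\gamma\circ\phi)''=\phi''\,\gamma'+(\phi')^2\,\gamma''.
\ee
Hence $\Gamma$ is well defined and $\Gamma(cv)=c^3\,\Gamma(v)$ for $c\in\C\setminus\{0\}$. It is smooth for $v\neq0$, again by lemma \ref{lem:A1}, and it becomes $C^1$ on $T\Mc$ if we set $\Gamma(0)=0$. For vectors $v,w$ at the same point define
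\[ \mathbf{W}(v,w):=v\wedge w-\Gamma(v),\qquad\text{and let}\quad W:=\mathbf{W}(f',f''). \]
Since $\phi''(0)$ is arbitrary in (\ref{eq:reparam}), for $v\neq0$ we have
\be
\label{eq:jetsoflines}
\mathbf{W}(v,w)=0\iff(v,w)=(\gamma'(0),\gamma''(0))\text{ for a parametrized $J$-line }\gamma.
\ee

\begin{lem}[\textbf{the Wronskian is adapted}]
\label{lem:W}
If $f(\C)$ is not contained in a $J$-line, then $W$ is an adapted section of $f^*\Lambda^2_{\C}T\Mc$.
\end{lem}

\begin{proof}[\textbf{proof of lemma \ref{lem:W}}]
The section $W$ is $C^1$. It vanishes at the zeros of $f'$ and is smooth elsewhere.

\medskip

\textit{Step 1: the inequality}. Let $u$ be any $J$-holomorphic map from a plane domain, and consider a point where $u'=v\neq0$ and $u''=w$. By (\ref{eq:derivative}),
\[ \nzb(u'\wedge u'')=u'\wedge[\nzb,\nz]\,u', \]
a curvature term that depends on $v$ only. By the chain rule, $\nzb(\Gamma(u'))$ consists of horizontal derivatives of $\Gamma$ in the directions $v$ and $Jv$, and of vertical derivatives in the directions $\nabla_xu'=w$ and $\nabla_yu'=Jw$. The vertical derivative of $\Gamma$ is $O(|v|^2)$ by homogeneity. Therefore
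\be
\label{eq:affine}
\nzb\big(\mathbf{W}(u',u'')\big)=R_0(v)+R_1(v)\,w,\qquad|R_1(v)|\leq C|v|^2,
\ee
where $R_1(v)$ is real linear and $R_0$, $R_1$ do not depend on $u$.

Take $u=f$ and choose $w_0$ with $\mathbf{W}(v,w_0)=0$ and $|w-w_0|=|W|/|v|$. By (\ref{eq:jetsoflines}) the pair $(v,w_0)$ comes from a parametrized line $\gamma$. Along $\gamma$ the Wronskian vanishes identically, so (\ref{eq:affine}) gives $R_0(v)+R_1(v)w_0=0$. Subtracting,
\[ |\nzb W|=|R_1(v)(w-w_0)|\leq C\,|f'|\,|W|. \]
The inequality extends by continuity to the zeros of $f'$.

\medskip

\textit{Step 2: $W\not\equiv0$}. Let $\Pi$ be the smooth map that sends $v\neq0$ to the $J$-line tangent to it. The differential of $z\mapsto f'(z)\in T\Mc$ is determined by $(f',f'')$, and $\Pi\circ\gamma'$ is constant for a parametrized line $\gamma$. If $W\equiv0$, then (\ref{eq:jetsoflines}) shows that $\Pi\circ f'$ has zero differential on $\{f'\neq0\}$. This set is connected and dense, so $f(\C)$ would lie in a single $J$-line.
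\end{proof}

Now let $L_1,\dots,L_q$ be distinct $J$-lines that do not contain $f(\C)$. Denote by $s_j$ their defining sections composed with $f$, and let $\si_j:=\si_{L_j}$. Outside a discrete set we can collect all the logarithmic derivatives in the function
\[ G:=1+|f'|+\frac{|f''|}{|f'|}+\sum_{j=1}^q\left(\frac{|\nabla s_j|}{|s_j|}+\frac{|\nabla\si_j|}{|\si_j|}\right). \]

\begin{lem}[\textbf{the Wronskian is small near the lines}]
\label{lem:compare}
For $i\neq j$ we have
\[ |W|\leq C\,G\,|\si_i|\,|\si_j|\leq C\,G^3\,|s_i|\,|s_j|. \]
\end{lem}

\begin{proof}[\textbf{proof of lemma \ref{lem:compare}}]
\textit{Step 1: one line}. Let $s$ define a $J$-line $L$. For every $J$-holomorphic map $u$,
\[ \nz\nz(s\circ u)=U(u',u''),\qquad U(v,w):=\p s(w)+H(v), \]
where $H$ is a smooth real quadratic expression in $v$, built from $\nabla(\p s)$.

Suppose first that $v_0$ is a unit vector tangent to $L$. The zeros of $\mathbf{W}(v_0,\cdot)$ form a complex affine line, and $|\mathbf{W}(v_0,w)|$ is the distance from $w$ to it. By (\ref{eq:jetsoflines}) these zeros come from parametrizations of $L$ itself, so the affine function $U(v_0,\cdot)$ vanishes on them. Its linear part $\p s$ has kernel $\C v_0$ and norm bounded from below. Thus $|\mathbf{W}(v_0,\cdot)|\leq C|U(v_0,\cdot)|$.

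Next let $v$ be any unit vector, based at $P$, and set $\delta_L(v):=|s(P)|+|\p s(v)|$. On the unit sphere bundle the pair $(s,\p s(v))$ vanishes transversally, exactly on the unit vectors tangent to $L$. So $v$ can be joined to such a vector by a path of length at most $C\delta_L(v)$. If we parallel transport $w$ along the way, $\mathbf{W}$ and $U$ change by at most $C\delta_L(v)(1+|w|)$. It follows that
\[ |\mathbf{W}(v,w)|\leq C\big(|U(v,w)|+\delta_L(v)(1+|w|)\big). \]
Apply this to $L=L_j$, $v=f'/|f'|$ and $w=f''/|f'|^2$. Then $\delta_L(v)$ is comparable to $|\si_j|/|f'|$, and $|U(f',f'')|\leq|\nabla\si_j|$. Multiplying by $|f'|^3$ we find
\be
\label{eq:oneline}
|W|\leq C\Big(|f'|\,|\nabla\si_j|+|\si_j|\big(|f'|^2+|f''|\big)\Big)\leq C\,G\,|f'|\,|\si_j|.
\ee

\medskip

\textit{Step 2: two lines}. No unit vector is tangent to both $L_i$ and $L_j$, so $\delta_{L_i}+\delta_{L_j}$ has a positive minimum. This says that $|f'|\leq C\max\{|\si_i|,|\si_j|\}$. Using (\ref{eq:oneline}) for the smaller of the two sections we get the first inequality. The second follows from $|\si_j|\leq G|s_j|$.
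\end{proof}

\section{Algebraic blow up of the zero section}
\label{blowup}

We return to a general $\Mc$. Blowing up the zero section of $E$ replaces it by the bundle $\mathbb{P}(E)$ of complex lines. The \textit{proper transform} of an adapted section $\si$ is the map $([\si],\si)$, defined away from the zeros. Its new component $[\si]$ moves along the fibres of $\mathbb{P}(E)$, in the direction $\p_x$, with speed
\[ p:=\frac{|(\nabla_x\si)^\perp|}{|\si|}, \]
where $\perp$ denotes the component orthogonal to $\C\si$. We are going to estimate the mass $\int p^2$ created by the blow up by means of the \textbf{angular form}
\[ \alpha:=\frac{\im\langle\nabla\si,\si\rangle}{|\si|^2}. \]
Hermitian products are linear in the first argument. We put $\ell:=\log|\si|$ and ${*d\ell}:=\ell_x\,dy-\ell_y\,dx$. Below, $d\alpha$ always denotes the differential computed outside the zeros of $\si$.

\begin{lem}[\textbf{positivity up to a bounded error}]
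\label{lem:positive}
For an adapted section $\si$ we have
\be
\label{eq:alpha}
|\alpha-{*d\ell}|\leq C|f'|,\qquad d\alpha\geq\big(p^2-C|f'|^2\big)\,dx\wedge dy,
\ee
where $C$ depends only on the curvature of $E$ and on the constant in (\ref{eq:adapted}). If $E$ is a line bundle with Chern form $\theta$, then $d\alpha=-2\pi f^*\theta$.
\end{lem}

\begin{proof}[\textbf{proof of lemma \ref{lem:positive}}]
Condition (\ref{eq:adapted}) says that $\nabla_y\si=i\nabla_x\si+O(|f'||\si|)$. Since $d\ell=\re\langle\nabla\si,\si\rangle/|\si|^2$, the first estimate follows.

Write $\alpha=\im\langle\nabla\hat\si,\hat\si\rangle$ with $\hat\si=\si/|\si|$, and differentiate. The component of $\nabla\hat\si$ along $\hat\si$ is $i\alpha\hat\si$ and makes no contribution, so
\[ d\alpha(\p_x,\p_y)=\im\big\langle[\nabla_x,\nabla_y]\hat\si,\hat\si\big\rangle+\frac{2\im\big\langle(\nabla_y\si)^\perp,(\nabla_x\si)^\perp\big\rangle}{|\si|^2}. \]
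The first term is $O(|f'|^2)$, and the second is at least $2p^2-Cp|f'|$. This gives the second estimate. In rank one only the curvature term is present.
\end{proof}

\begin{lem}[\textbf{Jensen's formula}]
\label{lem:jensen}
For an adapted section $\si$, the form $d\alpha$ is locally integrable and the distributional differential of $\alpha$ is $d\alpha+2\pi\nu_\si$. Moreover
\be
\label{eq:jensen}
\av{r}{\log|\si|}=I(r,\nu_\si)+\frac{1}{2\pi}\,I(r,d\alpha)+S(r).
\ee
In particular, if $E$ is a line bundle with $c_1(E)=d\,[\om]$, then
\be
\label{eq:jensenline}
\av{r}{\log|\si|}=I(r,\nu_\si)-d\;T(r)+S(r).
\ee
\end{lem}

\begin{proof}[\textbf{proof of lemma \ref{lem:jensen}}]
Near a zero of order $k$, (\ref{eq:similarity}) gives $\alpha=k\,d\arg(z-z_0)+\alpha_0$ with $\alpha_0\in L^4$. The integral of $|\alpha_0|$ on a disk of radius $\rho$ is $o(\rho)$. Hence there is a sequence of circles shrinking to $z_0$ along which $\oint|\alpha_0|\to0$.

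Remove the corresponding small disks, apply Stokes' theorem and pass to the limit. As $d\alpha$ is locally bounded from below, we find that it is locally integrable and that
\[ \int_{\p B_t}\alpha=2\pi\,\nu_\si(B_t)+\int_{B_t}d\alpha \]
whenever $\si$ has no zeros on $\p B_t$. The same argument with a test function gives the distributional differential.

By (\ref{eq:alpha}) the left hand side equals $2\pi t\frac{d}{dt}\av{t}{\ell}+O(t\,\av{t}{|f'|})$. Here $\av{t}{\ell}$ is locally absolutely continuous for $t>0$, by (\ref{eq:similarity}). Divide by $2\pi t$ and integrate from $1$ to $r$. We get (\ref{eq:jensen}) with an error $O(1+\Lc(r))$, and lemma \ref{lem:growth} applies. For (\ref{eq:jensenline}), choose a unitary connection whose Chern form is $d$ times $\om$.
\end{proof}

Proposition \ref{Prop:fmt} is the case $\si=s_f$ of (\ref{eq:jensenline}).

\medskip

To control the whole of $\nabla\si/|\si|$ we need to estimate the radial motion of the proper transform as well. This is achieved by inserting a bounded increasing weight in the integration by parts.

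\begin{lem}[\textbf{mass of the proper transform and logarithmic derivative}]
\label{lem:ldl}
Let $\si$ be adapted, with $|\si|\leq C(1+|f'|)$. Then, for most $r$,
\[ I(r,p^2)=O(T(r))\qquad\text{and}\qquad\av{r}{\log^+\frac{|\nabla\si|}{|\si|}}=O(\log T(r)). \]
\end{lem}

\begin{proof}[\textbf{proof of lemma \ref{lem:ldl}}]
\textit{Step 1: the mass}. Let $\phi(t):=3+\arctan t$, so that $1<\phi<5$. Let $\Phi$ be the primitive of $\phi$ with $\Phi(0)=0$, and set $\beta:=\phi(\ell)\,\alpha$. Then $d\beta=\phi(\ell)\,d\alpha+\phi'(\ell)\,d\ell\wedge\alpha$, and (\ref{eq:alpha}) yields
\[ d\beta\geq\Big(p^2+\frac{|d\ell|^2}{2(1+\ell^2)}-C|f'|^2\Big)dx\wedge dy,\qquad|\beta-{*d(\Phi\circ\ell)}|\leq C|f'|. \]
Along the shrinking circles used above, $\oint\beta$ tends to $2\pi k\,\phi(-\infty)$, which is positive. So $\int_{B_t}d\beta\leq\int_{\p B_t}\beta$. Integrating in $t$ as before,
\[ I(r,d\beta)\leq2\pi\,\av{r}{\Phi\circ\ell}+C(1+\Lc(r)). \]
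Since $\Phi\circ\ell\leq5\ell^+\leq5\log^+|f'|+C$, the right hand side is $O(T(r))$ for most $r$, by lemma \ref{lem:growth}. Hence, for most $r$,
\be
\label{eq:mass}
I\Big(r,\ p^2+\frac{|d\ell|^2}{1+\ell^2}\Big)=O(T(r)).
\ee

\medskip

\textit{Step 2: the logarithmic derivative}. Split $\nabla\si$ into its components parallel and orthogonal to $\si$. By (\ref{eq:adapted}) and (\ref{eq:alpha}), $|\nabla\si|/|\si|\leq C(p+|d\ell|+|f'|)$. So by (\ref{eq:mass}) the function
\[ h:=\frac{|\nabla\si|^2}{|\si|^2(1+\ell^2)} \]
satisfies $I(r,h)=O(T(r))$ for most $r$. Lemma \ref{lem:growth} then gives $\av{r}{h}=O(T(r)^4)$ for most $r$.

Furthermore, (\ref{eq:alpha}) and (\ref{eq:jensen}) give $\av{r}{\ell}\geq-CT(r)$, and therefore $\av{r}{|\ell|}=2\av{r}{\ell^+}-\av{r}{\ell}=O(T(r))$, for most $r$. We conclude by concavity:
\[ \av{r}{\log^+\frac{|\nabla\si|}{|\si|}}\leq\frac12\log\big(1+\av{r}{h}\big)+\log\big(1+\av{r}{|\ell|}\big). \qedhere \]
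\end{proof}

\begin{oss}
For $\si=f'$ the map $[\si]$ is the tangent lift of $f$ to $\mathbb{P}(T\Mc)$, and $d\alpha/2\pi$ is the pull-back of the Chern form of $\mathcal{O}(1)$. Then (\ref{eq:jensen}) gives $I(r,\nu_{f'})+\frac{1}{2\pi}I(r,d\alpha)\leq S(r)$. This is the tautological inequality of \cite{McQ}, now valid for every tame $J$ in every dimension.
\end{oss}

\section{Proof of the results}
\label{proof}

The estimates of the last two sections combine directly to give theorem \ref{thm:main3}, and with it theorem \ref{thm:main1} (remark \ref{oss:implies}).

\begin{proof}[\textbf{proof of theorem \ref{thm:main3}}]
The sections $f'$, $s_j$ and $\si_j$ are adapted and bounded by $C(1+|f'|)$. By lemmas \ref{lem:growth} and \ref{lem:ldl}, $\av{r}{\log G}=O(\log T(r))$ for most $r$. Lemma \ref{lem:compare} gives
\[ \max_{i\neq j}\big(\lambda_{L_i}+\lambda_{L_j}\big)\leq-\log|W|+3\log G+C. \]
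All tame structures are homotopic, so $c_1(\Lambda^2_{\C}T\Mc)=3[\om]$. By lemma \ref{lem:W} we may apply (\ref{eq:jensenline}) to $W$, and we obtain
\[ \av{r}{\max_{i\neq j}\big(\lambda_{L_i}+\lambda_{L_j}\big)}+I(r,\nu_W)\leq3\,T(r)+S(r). \]

It remains to show that $W$ vanishes to order at least $e(z_0)$ at each point $z_0$. Assume $e(z_0)>0$ and let $k_i$, $k_j$ be two multiplicities that realize the maximum in its definition. By (\ref{eq:simplepole}), $G=O(|z-z_0|^{-1})$. The first inequality of lemma \ref{lem:compare} then shows that the order of $W$ is at least
\[ (k_i-1)^++(k_j-1)^+-1. \]
One of $k_i$, $k_j$ exceeds $2$, so this number is at least $(k_i-2)^++(k_j-2)^+=e(z_0)$.
\end{proof}

\medskip

We turn to theorem \ref{thm:main2}, where we may assume $q>2m$. Let $s_j$ now denote the defining section of $D_j$ on $\Mc$, and give its line bundle a connection with Chern form $d_j\om$. For a $J$-holomorphic map $u$ from a plane domain, contained in no $D_j$, let $\nu_j$ be the measure that counts the zeros of $s_j\circ u$. For a test function $\psi$ put
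\[ \Fc_u(\psi):=\sum_{j=1}^q\frac{1}{d_j}\int\psi\,d\nu_j-(q-2m)\int\psi\,u^*\om . \]
The next lemma rests on the fact that potentials reappear in the limit of large area.

\begin{lem}
\label{lem:local}
Let $K\subset\Mc$ be a compact set, no point of which lies on more than $m$ of the $D_j$. For each $\eps>0$ there is $C_\eps$ with the following property. Let $B$ be a disk of radius $\rho$ and $2B$ the concentric disk of radius $2\rho$. Let $u$ be a $J$-holomorphic map from a neighbourhood of $\overline{2B}$ into $K$, contained in no $D_j$. Let $\psi\geq0$ be $\Lambda$-Lipschitz and vanish outside $B$. Then
\[ \Fc_u(\psi)\geq-\Lambda\rho\,\Big(\eps\int_{2B}u^*\om+C_\eps\Big). \]
\end{lem}

\begin{proof}[\textbf{proof of lemma \ref{lem:local}}]
By scaling we may take $B=B_1$ and $\Lambda=1$. If the statement fails, there are $u_k$ and $\psi_k$ with
\be
\label{eq:contra}
\Fc_{u_k}(\psi_k)<-\eps A_k-k,\qquad A_k:=\int_{B_2}u_k^*\om .
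\ee
The left hand side is at least $-qA_k$, so $A_k\to\infty$.

\medskip

\textit{Step 1: approximate potentials}. Let $\ell_{j,k}:=\log|s_j\circ u_k|\leq0$. By (\ref{eq:B}) the sections $s_j\circ u_k$ satisfy (\ref{eq:adapted}) with a constant independent of $k$. Lemma \ref{lem:positive} and the first assertion of lemma \ref{lem:jensen} are local, and give in $B_2$
\[ \Delta\ell_{j,k}=2\pi\,\nu_{j,k}-2\pi d_j\,u_k^*\om-d\eta_{j,k}, \]
for one-forms $\eta_{j,k}$ with $|\eta_{j,k}|\leq C|u_k'|$. Extend $\eta_{j,k}$ by zero and let $e_{j,k}$ be the convolution of $d\eta_{j,k}$ with $\frac{1}{2\pi}\log|z|$. The gradient of this kernel is locally integrable, so
\[ \|e_{j,k}\|_{L^1(B_2)}\leq C\|u_k'\|_{L^1(B_2)}\leq C\sqrt{A_k}. \]
Define
\[ w_k(z):=\frac{1}{A_k}\int_{B_2}\log|z-\cdot|\;u_k^*\om,\qquad w_{j,k}:=w_k+\frac{\ell_{j,k}+e_{j,k}}{d_jA_k}. \]
These functions are subharmonic in $B_2$, after modification on a null set, since
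\[ \Delta w_k=\frac{2\pi}{A_k}\,u_k^*\om,\qquad\Delta w_{j,k}=\frac{2\pi}{d_jA_k}\,\nu_{j,k}. \]

\medskip

\textit{Step 2: the limit}. The $w_k$ and the positive parts of the $w_{j,k}$ are bounded in $L^1(B_2)$. So all these functions are locally uniformly bounded from above. We use the compactness theorem for subharmonic functions (\cite{H}, theorem 4.1.9) and pass to a subsequence. Then $w_k$ converges in $L^1_{loc}$ and a.e.\ to a subharmonic function $w$. For each $j$, either $w_{j,k}$ converges in the same sense to a subharmonic function $w_j\leq w$, or it tends to $-\infty$ locally uniformly. Let $m'$ be the number of indices of the second kind. We can also assume that $e_{j,k}/A_k\to0$ a.e.\ and that $\psi_k\to\psi$ uniformly.

There is $c>0$ such that at each point of $K$ at most $m$ of the $|s_j|$ are smaller than $c$. Hence at almost every point at least $q-m$ of the limits are equal to $w$. In particular $m'\leq m$, and a.e.\ at most $m-m'$ of the $q-m'$ finite limits differ from $w$. By lemma \ref{lem:A2}, the sum of their Laplacians is at least
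\[ \big(q-m'-2(m-m')\big)\Delta w\geq(q-2m)\,\Delta w. \]
The other indices contribute non-negative terms to $\Fc_{u_k}$. Therefore $\liminf_k\Fc_{u_k}(\psi_k)/A_k\geq0$, which contradicts (\ref{eq:contra}).
\end{proof}

\begin{proof}[\textbf{proof of theorem \ref{thm:main2}}]
Let $A(t)=\int_{B_t}f^*\om$. Suppose first that $A$ is bounded. Then $f$ extends to a $J$-holomorphic sphere (\cite{MS}, theorem 4.1.2). At least $q-m$ of the $D_j$ miss $f(\infty)$, and for these $\nu_j(\C)=d_jA(\infty)$. So $N(r,D_j)/d_j=T(r)+o(T(r))$ for these indices, and the theorem follows.

Assume from now on that $A$ is unbounded, so that $\log r=o(T(r))$. For $1\leq a<b$ let
\[ \chi_{a,b}:=\int_a^b\mathbf{1}_{B_t}\,\frac{dt}{t}. \]
This function is $\frac1a$-Lipschitz and vanishes outside $B_b$, and $I(r,\mu)=\int\chi_{1,r}\,d\mu$. We must bound $\Fc_f(\chi_{1,r})$ from below. Fix $\eps>0$, take $K=\overline{f(\C)}$ and let $r$ be large. In what follows $C$ is an absolute constant.

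\medskip

\textit{Step 1: away from the boundary}. The function $\chi_{1,r/4}$ is the sum of the $\chi_{a,b}$ with $b=r/4,\,r/8,\dots$, $b>1$, and $a=\max\{b/2,1\}$. Lemma \ref{lem:local} bounds the contribution of each from below by $-2(\eps A(2b)+C_\eps)$. Since $A(2b)\log2\leq\int_{2b}^{4b}A\,dt/t$, we get
\be
\label{eq:inner}
\Fc_f(\chi_{1,r/4})\geq-C\eps\,T(r)-CC_\eps\log r .
\ee

\medskip

\textit{Step 2: the remaining part}. Let $R:=r(1+1/T(r))$. Take a Whitney covering of $B_R$ by disks $B^i$ whose radii $\rho_i$ are a quarter of the distance from their centres to $\p B_R$, and such that the $2B^i$ have bounded overlap. Take a subordinate partition of unity $\{\varphi_i\}$ with $|d\varphi_i|\leq C/\rho_i$.

On $B^i$ we have $\chi_{r/4,r}\leq C\rho_i/r$, so $\varphi_i\chi_{r/4,r}$ is $\frac Cr$-Lipschitz. By lemma \ref{lem:local},
\[ \Fc_f(\chi_{r/4,r})\geq-C\sum_{B^i\cap B_r\neq\emptyset}\frac{\rho_i}{r}\Big(\eps\int_{2B^i}f^*\om+C_\eps\Big). \]
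On $2B^i$ we have $\rho_i/r\leq1-|z|/R\leq\chi_{1,R}$. The disks in the sum satisfy $\rho_i\geq(R-r)/5$, and those of a given dyadic size contribute at most $C$ to $\sum\rho_i/r$. Hence
\be
\label{eq:outer}
\Fc_f(\chi_{r/4,r})\geq-C\eps\,T(R)-CC_\eps\log T(r).
\ee

By Borel's growth lemma (\cite{Ha}, lemma 2.4, applied in the variable $\log r$), $T(R)\leq2T(r)$ for most $r$. The exceptional set does not depend on $\eps$. Adding (\ref{eq:inner}) and (\ref{eq:outer}), we see that outside this set $\liminf\Fc_f(\chi_{1,r})/T(r)\geq-C\eps$. Now let $\eps\to0$.
\end{proof}

\begin{proof}[\textbf{proof of corollary \ref{cor:green}}]
Suppose that there is no such bound. Brody's reparametrization \cite{Br} and elliptic regularity then give an entire curve $f$ that is a locally smooth limit of $J$-holomorphic disks omitting all the $D_j$.

If $s_j\circ f\not\equiv0$, then it has no zeros, because a zero has positive winding number by (\ref{eq:similarity}) and would persist on the approximating disks. So $f$ is contained in a certain number $k\leq m$ of the hypersurfaces and omits the other $q-k$. At most $m-k$ of the latter pass through any point of $\overline{f(\C)}$. Since $q-k>2(m-k)$, this contradicts theorem \ref{thm:main2}.
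\end{proof}

\begin{oss}
\label{oss:dimsix}
In $\CP^3$ Cartan's constant $4$ is not valid, even for curves that lie in no $J$-hypersurface. Take six standard planes in general position, and let $L$ be the line joining the common point of the first three to that of the last three. The exponential map onto $L$ minus these two points omits all six planes.

Near another point $P\in L$ choose holomorphic coordinates $(z,w_1,w_2)$ with $L=\{w=0\}$. Modify the standard structure by declaring that
\[ dz,\qquad\theta_1=dw_1-\eta\,\bar w_2\,d\bar z,\qquad\theta_2=dw_2+\eta\,\bar w_1\,d\bar z \]
have type $(1,0)$, where $\eta$ is a small cut-off function supported near $P$ with $\eta(P)>0$. The new structure $J$ is tame, and $L$ and the six planes are still pseudo holomorphic.

A $J$-hypersurface containing $L$ would have tangent space $\ker(a\theta_1+b\theta_2)$ at $P$, with $(a,b)\neq(0,0)$. The $(0,2)$-part of $a\,d\theta_1+b\,d\theta_2$ would have to vanish on this space. At $P$ it equals $\eta\,(b\,d\bar w_1-a\,d\bar w_2)\wedge d\bar z$. On the vectors $(0,b,-a)$ and $(1,0,0)$ it takes the value $\eta(P)(|a|^2+|b|^2)\neq0$, so no such hypersurface exists.
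\end{oss}

\appendix
\section{Appendix}

The following facts on a tame structure $J$ on $\CP^2$ are due to Gromov \cite{Gro}; see also \cite{HLS} and \cite{Sik}. The $J$-lines are embedded, and two distinct ones meet transversally at exactly one point. They are Fredholm regular and form a smooth family, parametrized by a non-empty closed $4$-manifold $\Mc^*$. The tangent space of $\Mc^*$ at $L$ is the kernel of a real Cauchy-Riemann operator on the normal bundle of $L$, which has degree $1$. We recall the proof of a well-known consequence.

\begin{lem}
\label{lem:A1}
[\textbf{lines depend smoothly on a tangent direction}]

The map $(L,P)\mapsto T_PL$, defined for $L\in\Mc^*$ and $P\in L$, is a diffeomorphism onto $\mathbb{P}(T\CP^2)$.
\end{lem}

\begin{proof}[\textbf{proof of lemma \ref{lem:A1}}]
This is a smooth map between closed $6$-manifolds, with connected target. It is injective because distinct lines are transverse. A vector in the kernel of its differential gives a solution $\xi$ of the normal Cauchy-Riemann equation that vanishes at $P$ together with its first derivative. The zeros of a non-trivial solution count positively, with total order $1$. So $\xi=0$, and the vector is tangent to $\{L\}\times L$. As it does not move $P$, it is zero. The map is thus an injective local diffeomorphism, and its image is open and closed.
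\end{proof}

\medskip

The second lemma is due to Eremenko and Sodin \cite{ES}. For completeness we give a proof by dilations, modelled on the argument in \cite{E}.

\begin{lem}
\label{lem:A2}
[\textbf{comparison of Riesz measures}]

Let $w,w_1,\dots,w_q$ be subharmonic functions on a disk, none identically $-\infty$. Assume that $w_j\leq w$ for all $j$, and that at almost every point at most $m$ of these inequalities are strict. Then $\sum_j\Delta w_j\geq(q-2m)\,\Delta w$.
\end{lem}

\begin{proof}[\textbf{proof of lemma \ref{lem:A2}}]
Let $\mu=\Delta w$ and let $\rho_j\geq0$ be the density of the absolutely continuous part of $\Delta w_j$ with respect to $\mu$. It suffices to show that at $\mu$-a.e.\ point at most $2m$ of the $\rho_j$ are smaller than $1$.

\medskip

\textit{Step 1}. By the differentiation theorem for Radon measures, $\mu$-a.e.\ point $a$ satisfies
\[ |\Delta w_j-\rho_j(a)\mu|\,(B_r(a))=o\big(\mu(B_r(a))\big),\qquad\liminf_{r\to0}\frac{\mu(B_r(a))}{r^2}>0. \]
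Fix such a point. There are radii $r_k\to0$ with $\mu(B_{r_k}(a))\leq8\mu(B_{r_k/2}(a))$, since otherwise $\mu(B_r(a))=O(r^3)$.

Dilate $B_{r_k}(a)$ to $B_1$ and normalize the restriction of $\mu$ to a probability measure $\mu_k$. Let $U_k$ be the convolution of $\mu_k$ with $\frac{1}{2\pi}\log|z|$. Along a subsequence $U_k\to U$ in $L^1(B_1)$ and a.e. The measure $\Delta U$ gives mass at least $1/8$ to $\overline{B_{1/2}}$, so $U$ is not harmonic in $B_1$.

\medskip

\textit{Step 2}. Suppose that $\rho_j(a)<1$ for $j=1,\dots,2m+1$. For these indices set
\[ V_{j,k}(z):=\frac{(w-w_j)(a+r_kz)}{(1-\rho_j(a))\,\mu(B_{r_k}(a))}\geq0. \]
The total variation of $\Delta V_{j,k}-\mu_k$ in $B_1$ tends to zero. Hence $V_{j,k}=U_k-H_{j,k}+\epsilon_{j,k}$, where $H_{j,k}$ is harmonic and $\epsilon_{j,k}\to0$ in $L^1(B_1)$. As $V_{j,k}\geq0$, the $H_{j,k}$ are locally uniformly bounded from above. By Harnack's principle, along a further subsequence $V_{j,k}\to U-H_j$ a.e., where each $H_j$ is harmonic or identically $-\infty$.

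At almost every point and for every $k$, at least $m+1$ of the $V_{j,k}$ vanish. So at almost every point at least $m+1$ of the $H_j$ are equal to $U$. Consequently there is a set $Z$ of $m+1$ indices such that $H_j=U$ for all $j\in Z$ on a common set of positive measure. Being real analytic, these $H_j$ all coincide with one harmonic function $H$.

Any two sets of $m+1$ indices out of $2m+1$ intersect. It follows that $U=H$ almost everywhere in $B_1$, which contradicts step 1.
\end{proof}

\end{document}
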